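\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\Pri}{\mathbf{\Delta}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\syn}{\mathrm{syn}}
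\newcommand{\fin}{\mathrm{fin}}
\newcommand{\BT}{\mathrm{BT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\pdiv}[1]{(\text{$p$-div}/#1)^{\log}_{\mathrm d}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Crys}{Crys}
\DeclareMathOperator{\Cris}{Cris}

\title[Dieudonn\'e theory for log $p$-divisible groups]{Dieudonn\'e theory for log $p$-divisible groups over arbitrary bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify log $p$-divisible groups, their truncations, and finite Kummer flat group log schemes of $p$-power order, all with representable duals, over an arbitrary fs log scheme on which $p$ is locally nilpotent. The classifying objects are $F$-gauges of Hodge--Tate weights $0$ and $1$ on a logarithmic syntomification of the base. We then prove that truncated log Barsotti--Tate groups, and their analogues for any reductive group with a minuscule cocharacter, form smooth algebraic stacks. Finally, we classify log $p$-divisible groups by log Dieudonn\'e crystals over every log regular scheme of characteristic $p$.
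\end{abstract}

\maketitle

\section*{Introduction}

Kato introduced log $p$-divisible groups and finite Kummer flat group log schemes in order to follow the torsion of an abelian variety through a degeneration \cite{Kat23}. The basic problem of the theory, which gave his paper its title, is to describe these objects by linear algebra. In this paper we give such a description over every fs log scheme on which $p$ is locally nilpotent. We work with the objects whose Cartier duals are also representable. These include the torsion subgroups of log abelian varieties \cite[Prop.~4.5]{Kat23}.

Over a noetherian henselian local ring with a neat chart, such an object is a classical one together with a monodromy operator. This theorem is due to Kato, and W\"urthen and Zhao gave a complete proof \cite[\S 2]{WZ1}. The description depends on the chart, and for $p$-divisible groups it does not spread out to \'etale neighbourhoods (Remark \ref{rmk:igusa}).

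Classifications by crystals are known under regularity assumptions. W\"urthen and Zhao \cite{WZ2} treat the ring of integers of a $p$-adic field (see also \cite[Rem.~1.1]{Ino}). Inoue \cite{Ino} treats semistable formal schemes, and D'Addezio \cite[Thm.~3.7]{DA} treats noetherian Frobenius-smooth log schemes in characteristic $p$. When the log structure is trivial, no assumption on the base is needed: extending work of Ansch\"utz and Le Bras \cite{ALB}, Gardner--Madapusi \cite{GM} and Madapusi--Mondal \cite{MM} obtain a classification by $F$-gauges, that is, by perfect complexes on the syntomification of Drinfeld and Bhatt--Lurie.

The first section describes Kato's categories in terms of root stacks. In the second section we define a log syntomification $S^{\syn}_{\log}$, modelled on Olsson's log prismatic stack (see \cite[App.~A]{Pen}). The third section proves the main result.

\begin{theorem*}[See Theorem \ref{thm:main}]
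Let $S$ be an fs log scheme on which $p$ is locally nilpotent. There are canonical equivalences of categories, compatible with Cartier duality, between
\begin{enumerate}[(1)]
\item finite Kummer flat group log schemes of $p$-power order with representable dual, and $p$-power torsion perfect complexes on $S^{\syn}_{\log}$ of Tor-amplitude $[-1,0]$ and Hodge--Tate weights $0,1$;
\item $n$-truncated log Barsotti--Tate groups, and vector bundles on $S^{\syn}_{\log}\otimes\Z/p^n$ of Hodge--Tate weights $0,1$;
\item log $p$-divisible groups with representable dual, and vector bundles on $S^{\syn}_{\log}$ of Hodge--Tate weights $0,1$.
\end{enumerate}
\end{theorem*}

The base need not be noetherian, reduced or log regular, and its characteristic monoids need not be free. The theorem extends to $p$-adic formal bases (Remark \ref{rmk:formal}).

The fourth section concerns moduli. Let $\sG$ be a reductive group over $\Z_p$ and $\mu$ a minuscule cocharacter defined over an unramified extension $\cO$ of $\Z_p$. Replacing vector bundles by $\sG$-torsors gives the notion of an $n$-truncated log $(\sG,\mu)$-aperture. The next result is the logarithmic form of Drinfeld's algebraicity conjecture, whose classical form is \cite[Thm.~D]{GM}. For $\sG=\mr{GL}_h$ it extends Grothendieck's smoothness theorem \cite{Ill} to truncated log Barsotti--Tate groups.

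\begin{theorem*}[See Theorem \ref{thm:moduli}]
Let $S$ be an fs log scheme over $\cO$ on which $p$ is locally nilpotent. The $n$-truncated log $(\sG,\mu)$-apertures on strict $S$-schemes form an algebraic stack, smooth of relative dimension $0$ over $S$. The truncation maps between these stacks are smooth.
\end{theorem*}

In the last section we return to crystals. The result below is due to D'Addezio for Frobenius-smooth log schemes. We impose no finiteness condition on Frobenius and no freeness condition on the log structure. In particular, the underlying scheme may have arbitrary toric singularities.

\begin{theorem*}[See Theorem \ref{thm:crys}]
Over a log regular scheme of characteristic $p$, the category of log $p$-divisible groups with representable dual is anti-equivalent to the category of Dieudonn\'e crystals on the log crystalline site.
\end{theorem*}

We deduce these results from the classical theorems of \cite{GM,MM,ALB}, applied over the $p$-power infinite root stack. Passing to Kummer covers is also the method of \cite{WZ2,Ino}. Its formulation by root stacks comes from \cite{TV}, and for cohomology without coefficients from \cite{BLMP}. Three issues arise over a general base.

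First, one has to decide which $F$-gauges descend from the root stack. We show that this is detected by the Hodge realization, and that Frobenius forces it for vector bundles (compare \cite[\S 7]{Kat23} and \cite[\S 3]{DA}). Second, this condition has to be matched with representability of a group and its dual. Third, Kummer covers are usually not flat. The root stack that computes $F$-gauges is therefore derived, while the one that computes Kato's objects is classical. We show that the difference is invisible to the objects in question.

\section{Finite Kummer flat group log schemes and root stacks}

\subsection{Kato's categories}
Fix a prime $p$. Let $S$ be an fs log scheme on which $p$ is locally nilpotent, and put $\overline M_S=M_S/\cO_S^\times$. All group schemes in the following definitions are commutative.

We use the notation of \cite[\S 1]{WZ1}. An abelian sheaf on the Kummer flat site of $S$ is \textbf{classical} if it is represented by a finite locally free group scheme with the log structure induced from $S$. The locally classical sheaves form the category $(\fin/S)_{\mr f}$. Those which are representable by fs log schemes form $(\fin/S)_{\mr r}$. We say that $G$ lies in $(\fin/S)_{\mr d}$ if $G$ and its Cartier dual $G^*$ lie in $(\fin/S)_{\mr r}$. A superscript $p$ indicates objects of $p$-power order.

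Let $\BT_n(S)\subset(\fin/S)^p_{\mr d}$ consist of the objects which are, Kummer flat locally, classical $n$-truncated Barsotti--Tate groups. The category of log $p$-divisible groups with representable dual is
\[\pdiv{S}=\varprojlim_n\BT_n(S).\]
All these categories are stacks for the \'etale topology of $S$.

\subsection{Charts and root stacks}
For a commutative monoid $M$ put
\[Z_M=\Spec\Z[M],\qquad T_M=\Spec\Z[M^{\gp}],\qquad \cA_M=[Z_M/T_M].\]
Let $\varphi$ denote the endomorphism of each of these induced by multiplication by $p$ on $M$. A quotient $[X/T]$ is understood as the realization of the action groupoid $X\times T^\bullet$, so that an object on it is a $T$-equivariant object on $X$.

\begin{defn}
A \textbf{chart} $(U,P)$ of $S$ consists of an affine \'etale $S$-scheme $U$, a sharp fs monoid $P$, and a homomorphism $P\to\Gamma(U,\overline M_S)$ which locally lifts to a chart in the usual sense. A morphism $(U',P')\to(U,P)$ is an $S$-morphism $U'\to U$ together with a compatible homomorphism $P\to P'$.
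\end{defn}

The charts through a geometric point $s$ form a cofiltered category, since those with $P=\overline M_{S,s}$ are coinitial. Hence every \'etale stack $\mc F$ satisfies
\begin{equation}\label{eq:charts}
\mc F(S)=\varprojlim_{(U,P)}\mc F(U).
\end{equation}
The liftings of $P^{\gp}\to\overline M_U^{\gp}$ to $M_U^{\gp}$ form a $T_P$-torsor $\tU\to U$ with an equivariant map $\tU\to Z_P$. This defines a map $U\to\cA_P$, functorially in the chart.

More generally, let $C$ be an animated ring, and let $Y=\Spec C\to\cA_P$ be given by a $T_P$-torsor $\widetilde Y=\Spec\widetilde C$. Let $Q$ be either $\frac1mP$ or $P[1/p]$. Put
\[\widetilde Y_Q=\Spec\bigl(\widetilde C\otimes^L_{\Z[P]}\Z[Q]\bigr),\qquad Y_Q=[\widetilde Y_Q/T_Q].\]
Thus $Y_Q$ is the derived \textbf{root stack} $Y\times_{\cA_P}\cA_Q$. We write $\widetilde Y_Q^{\cl}$ and $Y_Q^{\cl}$ for the classical truncations. When $Q=P[1/p]$ we replace the subscript $Q$ by $\infty$.

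The coordinate ring of $\widetilde Y_Q$ is graded by $Q^{\gp}$. Since $Q\cap P^{\gp}=P$, \emph{its part of degree $0$ is $C$}.

Let $y\colon\Spec k\to\widetilde Y_Q$ be a geometric point, and let $F\subset Q$ be the face of elements that do not vanish at $y$. The stabilizer of $y$ in $T_Q$ is the \textbf{inertia group}
\[\Gamma_y=\Spec\Z[\Lambda_y],\qquad\Lambda_y=Q^{\gp}/(P^{\gp}+F^{\gp}).\]
If $E$ is a perfect complex on $Y_Q$ or $Y_Q^{\cl}$, then $y^*E$ is graded by $\Lambda_y$. The degrees that occur are the \textbf{inertia weights} of $E$ at $y$. We call $E$ \textbf{unramified} if all its inertia weights are $0$. For a quasi-coherent sheaf of finite type we use the same terms, with the ordinary fibre.

\begin{lem}\label{lem:descent}
Let $Y'$ be $Y_Q$, or $Y_Q^{\cl}$ if $C$ is discrete.
\begin{enumerate}[(1)]
\item The functor $\Perf(Y)\to\Perf(Y')$ is fully faithful, with essential image the unramified complexes. It preserves and reflects Tor-amplitude.
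\item For a quasi-coherent sheaf of finite type on $Y_Q^{\cl}$, the points of $Y$ over which it is unramified form an open set.
\end{enumerate}
\end{lem}

\begin{proof}
Write $Y'=[\Spec B/T_Q]$. Complexes on $Y'$ are graded $B$-modules. Full faithfulness follows from $B_0=C$, and Tor-amplitude is tested at geometric points. Pull-backs are clearly unramified.

Let $y$ lie over $x\in Y$. The orbit of $y$ is the closed subscheme $\Spec k[P^{\gp}+F^{\gp}]$ of the geometric fibre of $\Spec\pi_0B$, and it contains all points of that fibre. This has two consequences.
\begin{enumerate}[(a)]
\item For a graded $\pi_0B$-module $M$, the image of $M_0$ spans the part of $y^*M$ of weight $0$.
\item A $T_Q$-stable closed subset of $\Spec\pi_0B$ which does not contain $y$ misses the preimage of a neighbourhood of $x$. Here we also use that $\pi_0B$ is integral over $\pi_0\widetilde C$.
\end{enumerate}
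Assertion (2) follows by applying (a) and (b) to the support of $M/(\pi_0B\cdot M_0)$.

Now suppose that $E$ has only the inertia weight $0$ at $y$. We show that $E$ is a pull-back near $x$, by induction on the total dimension of $H^*(y^*E)$. If $y^*E=0$, apply (b) to the support of $E$. Otherwise let $b$ be maximal with $H^b(y^*E)\ne0$. By (b) we may shrink $Y$ so that $E$ has no cohomology above degree $b$. By (a) there is a graded map $B^r[-b]\to E$ which induces an isomorphism on $H^b$ of the fibres at $y$. The induction hypothesis applies to its cone, and full faithfulness shows that $E$ is a pull-back near $x$. So for unramified $E$ the complex $E_0$ is perfect and $E_0\otimes_CB\to E$ is an isomorphism.
\end{proof}

\subsection{Equivariant group schemes}
For a finite group scheme $G$ over a field, let $\omega_G$ be its cotangent space at the origin.

\begin{lem}\label{lem:action}
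Let $k$ be an algebraically closed field of characteristic $p$. Let $G$ be a finite commutative group scheme over $k$ killed by $p^n$, with an action of $\Gamma=\Spec k[\Lambda]$.
\begin{enumerate}[(1)]
\item $\Gamma$ acts trivially on $\omega_G$ if and only if it acts trivially on $G^\circ$.
\item $\Gamma$ acts trivially on both $\omega_G$ and $\omega_{G^*}$ if and only if
\begin{equation}\label{eq:unip}
(\gamma-1)(\gamma'-1)=0\quad\text{in }\mr{End}(G_C)
\end{equation}
for all $k$-algebras $C$ and all $\gamma,\gamma'\in\Gamma(C)$. In this case every $\gamma^{p^n}$ acts trivially.
\end{enumerate}
\end{lem}

\begin{proof}
The $\Lambda$-graded algebra $\cO(G^\circ)$ is generated by homogeneous lifts of a basis of $\omega_G$. This gives (1).

If $\Gamma$ acts trivially on $G^\circ$ and on $(G^*)^\circ\supset(G/G^\circ)^*$, then $\gamma-1$ kills $G^\circ$ and has image in $G^\circ$. This gives \eqref{eq:unip}, and then $\gamma^{p^n}-1=p^n(\gamma-1)=0$.

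Conversely, \eqref{eq:unip} implies the same relation on $\omega_G$ and $\omega_{G^*}$. Take for $(\gamma,\gamma')$ the universal point of $\Gamma\times\Gamma$. On a nonzero weight space of weight $\lambda$ the relation reads $(e^\lambda-1)\otimes(e^\lambda-1)=0$ in $k[\Lambda]\otimes k[\Lambda]$. Hence $\lambda=0$.
\end{proof}

\begin{prop}\label{prop:groups}
Let $(U,P)$ be a chart. Then $(\fin/U)^p_{\mr d}$ is equivalent to the category of finite locally free group schemes $G$ of $p$-power order on $U_\infty^{\cl}$ such that each $\Gamma_y$ acts trivially on $\omega_{G_y}$ and $\omega_{G_y^*}$. The equivalence is functorial in the chart. The subcategory $\BT_n(U)$ corresponds to those $G$ which are $n$-truncated Barsotti--Tate groups.
\end{prop}

\begin{proof}
Let $Q=\frac1mP$. With the log structure defined by $Q$, the scheme $\tU_Q^{\cl}$ is a Kummer flat $T_Q$-torsor over $U$. By descent of sheaves, the objects of $(\fin/U)_{\mr f}$ that become classical on it are the finite locally free group schemes on $U_Q^{\cl}$. Every object arises in this way for some $m$, because a quasi-compact Kummer flat cover becomes strict after extracting enough roots \cite[Prop.~2.7]{Kat21}. By Lemma \ref{lem:descent}, applied to its Hopf algebra, such a group $G$ is classical on $U$ if and only if each $\Gamma_y$ acts trivially on $G_y$.

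Let $G$ have $p$-power order. We claim that $G$ is representable if and only if $\omega_G$ is unramified. For noetherian $U$, Kato shows that $G$ is representable if and only if its identity component over each geometric point of $U$ is classical \cite[Prop.~2.7(2), Prop.~2.16]{Kat23}. The claim then follows from Lemma \ref{lem:action}(1). For general $U$, necessity follows by restricting to geometric points. For sufficiency, descend $G$ and the map $U\to\cA_P$ to a noetherian affine scheme $U_0$. By Lemma \ref{lem:descent}(2), $\omega_G$ is unramified over an open subset of $U_0$ containing the image of $U$, and there $G$ is representable.

Now let $G\in(\fin/U)_{\mr d}$ be killed by $p^n$, and take $m$ divisible by $p^n$. By the claim and Lemma \ref{lem:action}(2), the image of the $p^n$-th power map of $\Gamma_y$ acts trivially on $G_y$. This image is the inertia group of $U_Q$ over $U_{p^{-n}P}$. So $G$ is already classical on $\tU^{\cl}_{p^{-n}P}$.

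Thus $(\fin/U)^p_{\mr d}$ is the union over $r$ of the categories of groups on $U^{\cl}_{p^{-r}P}$ satisfying the stated condition. The scheme $\tU^{\cl}_\infty\times T_\infty^j$ is the inverse limit of its analogues at these finite levels, and the transition maps of the inertia groups are faithfully flat. The equivalence follows by finite presentation. The last assertion holds because a finite locally free group killed by $p^n$ is $n$-truncated Barsotti--Tate if and only if its geometric fibres are.
\end{proof}

\section{Log $F$-gauges}

\subsection{The syntomification}\label{ss:syn}
We recall what we need from \cite[\S 5.3, \S 5.4]{Bha} and \cite[\S 6]{GM}. The stacks in this section are functors on animated rings $C$ in which $p$ is nilpotent, and all fibre products are derived.

A point $x\in\Z_p^{\cN}(C)$, that is, a filtered Cartier--Witt divisor, determines an animated $W(C)$-algebra $\Wb_x(C)$. For $Y=\Spec R$, the stack $Y^{\cN}\to\Z_p^{\cN}$ has fibre $\Map(R,\Wb_x(C))$ over $x$. The prismatization $Y^{\Pri}\to\Z_p^{\Pri}$ is defined in the same way from the quotients $W(C)/I$ by Cartier--Witt divisors. Both constructions preserve fibre products. They have the following properties.

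\begin{enumerate}[(a)]
\item On $C$-algebras, $\Wb_x$ is an fpqc sheaf of derived $p$-complete rings, and $W\to\Wb_x$ is fpqc locally surjective on $\pi_0$. There are a Cartier--Witt divisor $I$ and a natural map $\rho\colon\Wb_x(C)\to W(C)/I$ lying over the Frobenius $F$ of $W(C)$. If $C$ is a perfect field, then $\rho$ is an isomorphism onto $C$.
\item There are open immersions $j_{\HT},j_{\dR}\colon\Z_p^{\Pri}\to\Z_p^{\cN}$. Along each of them $\Wb$ pulls back to $W/I$. The structure map $W\to\Wb$ becomes the projection for $j_{\HT}$, and the projection composed with $F$ for $j_{\dR}$. The syntomification $Y^{\syn}$ is the coequalizer of the two resulting maps $Y^{\Pri}\to Y^{\cN}$.
\item Over the Hodge point $B\Gm\to\Z_p^{\cN}$, the map $W(C)\to\Wb_x(C)$ factors through $C$. This gives the Hodge map $Y\times B\Gm\to Y^{\cN}$.
\item For a perfect field $k$ we have $k^{\cN}=[\Spf(W(k)[u,t]/(ut-p))/\Gm]$, and the Hodge point is $u=t=0$. In particular $k^{\cN}$ is connected, and a perfect complex on it vanishes if it vanishes at the Hodge point.
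\end{enumerate}

An \textbf{$F$-gauge} is a perfect complex on $Y^{\syn}$. An $F$-gauge \textbf{of level $n$} is a perfect complex on $Y^{\syn}\otimes\Z/p^n$. Pull-back along the Hodge map gives the \textbf{Hodge realization}, a graded perfect complex $\bigoplus_i\mr{gr}^i$. As in \cite{MM}, having Hodge--Tate weights $0,1$ means that only $\mr{gr}^0$ and $\mr{gr}^{-1}$ can be nonzero.

For a commutative monoid $M$, the homomorphism $\Z[M]\to W(\Z[M])$, $m\mapsto[m]$, defines the \textbf{Teichm\"uller map}
\[\tau\colon Z_M\times\Z_p^{\cN}\longrightarrow Z_M^{\cN}.\]
It is natural in $M$, and over the Hodge point it is the Hodge map. Let $\tau^{\Pri}$ be its analogue for the prismatization. Since $F[m]=[m]^p$, property (b) gives
\begin{equation}\label{eq:tau}
j_{\HT}^*\tau=\tau^{\Pri},\qquad j_{\dR}^*\tau=\tau^{\Pri}\circ\varphi.
\end{equation}

\subsection{The log syntomification}
Let $(U,P)$ be a chart. The simplicial scheme $Z_P\times T_P^\bullet$ comes from the cosimplicial monoid $P\oplus(P^{\gp})^\bullet$. We may therefore use $\tau$ to form
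\[\mc X_\bullet=(\tU\times T_P^\bullet)^{\cN}\times_{(Z_P\times T_P^\bullet)^{\cN}}\bigl(Z_P\times T_P^\bullet\times\Z_p^{\cN}\bigr).\]
We have $\mc X_j=\mc X_0\times T_P^j$. Put $U^{\cN}_{\log}=[\mc X_0/T_P]$; it comes with a map to $\cA_P$. Informally, a $C$-point of $U^{\cN}_{\log}$ is a map $\Spec\Wb_x(C)\to U$ together with a log structure on $C$ whose Teichm\"uller lift induces the log structure pulled back from $U$.

Let $U^{\Pri}_{\log}$ and $U^{\Pri'}_{\log}$ be the pull-backs of $U^{\cN}_{\log}$ along $j_{\HT}$ and $j_{\dR}$ respectively. By \eqref{eq:tau}, the second is the base change of the first along $\varphi\colon\cA_P\to\cA_P$. Let $\nu\colon U^{\Pri'}_{\log}\to U^{\Pri}_{\log}$ be the projection.

\begin{defn}
The \textbf{log syntomification} $U^{\syn}_{\log}$ of the chart is the coequalizer of
\[j_{\dR},\ j_{\HT}\circ\nu\colon\ U^{\Pri'}_{\log}\rightrightarrows U^{\cN}_{\log}.\]
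We let $S^{\syn}_{\log}$ be the colimit of the $U^{\syn}_{\log}$ over all charts of $S$. A \textbf{log $F$-gauge} is a perfect complex on $S^{\syn}_{\log}$, and log $F$-gauges of level $n$ are defined likewise.
\end{defn}

On a chart, a log $F$-gauge is thus a perfect complex $E$ on $U^{\cN}_{\log}$ with an isomorphism $j_{\dR}^*E\cong\nu^*j_{\HT}^*E$. Because $\tau$ restricts to the Hodge map, there is a Hodge map $[\tU/T_P]\times B\Gm\to U^{\cN}_{\log}$. So a log $F$-gauge has a Hodge realization on $U$, and Hodge--Tate weights.

\subsection{Comparison with the root stack}
We begin with a computation over a field.

\begin{lem}\label{lem:point}
Let $k$ be an algebraically closed field of characteristic $p$, let $\Lambda$ be a $p$-power torsion abelian group, and let $\Gamma=\Spec\Z[\Lambda]$. Let $E$ be a $\Gamma$-equivariant $F$-gauge over $k$, possibly of level $n$. Write $\bigoplus_{\lambda\in\Lambda}E_\lambda$ for the graded perfect complex on $k^{\cN}$ obtained by pulling $E$ back along
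\[\tau\colon k^{\cN}\times\Gamma^\bullet\longrightarrow(\Spec k\times\Gamma^\bullet)^{\cN}.\]
\begin{enumerate}[(1)]
\item $E_\lambda\neq0$ if and only if $\lambda$ is a weight of $\Gamma$ on the Hodge realization of $E$.
\item If $E$ is a vector bundle, then $E_\lambda=0$ for all $\lambda\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (d), since $\tau$ restricts to the Hodge map. For (2), the gluing isomorphism of $E$ and \eqref{eq:tau} give
\[j_{\dR}^*E_\lambda\cong\bigoplus_{p\lambda'=\lambda}j_{\HT}^*E_{\lambda'}.\]
The stack $k^{\cN}$ is connected, so each $E_\lambda$ has constant rank. Hence the finite set $\Sigma=\{\lambda:E_\lambda\neq0\}$ satisfies $\Sigma=p\Sigma$. As $\Lambda$ is $p$-power torsion, $\Sigma\subset\{0\}$.
\end{proof}

Put $Y_\bullet=\tU_\infty\times T_\infty^\bullet$, and let $U_\infty^{\syn}$ be the realization of $Y_\bullet^{\syn}$. No log structure enters this definition. An $F$-gauge on $U_\infty^{\syn}$ has a Hodge realization on $U_\infty$.

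\begin{prop}\label{prop:roots}
There is a map $\pi\colon U_\infty^{\syn}\to U^{\syn}_{\log}$, functorial in the chart, with the following properties.
\begin{enumerate}[(1)]
\item The functor $\pi^*$ is fully faithful on perfect complexes. It preserves and reflects Tor-amplitude and Hodge--Tate weights.
\item Its essential image consists of the $F$-gauges with unramified Hodge realization.
\item It is an equivalence on vector bundles.
\end{enumerate}
The same holds at every level $n$.
\end{prop}

\begin{proof}
The root stack $U^{\cN}_{\log}\times_{\cA_P}\cA_\infty$ is the realization of
\[(\tU\times T_P^\bullet)^{\cN}\times_{(Z_P\times T_P^\bullet)^{\cN}}\bigl(Z_\infty\times T_\infty^\bullet\times\Z_p^{\cN}\bigr).\]
By Lemma \ref{lem:teich}, $\tau$ identifies the last factor with $(Z_\infty\times T_\infty^\bullet)^{\cN}$. Therefore this simplicial object is $Y_\bullet^{\cN}$.

The map $\nu$ lifts to the root stacks, covering the automorphism $\varphi$ of $Z_\infty\times T_\infty^\bullet$. By \eqref{eq:tau}, this lift is the identification of the two open copies of $Y_\bullet^{\Pri}$ in $Y_\bullet^{\cN}$. This defines $\pi$.

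Apply Lemma \ref{lem:descent} to all affine points of $U^{\cN}_{\log}$ and of $U^{\Pri'}_{\log}$, and pass to the limit. We obtain (1). We also find that an $F$-gauge $E$ on $U_\infty^{\syn}$ descends if and only if it is unramified as a complex on the root stack of $U^{\cN}_{\log}$. Indeed, the gluing isomorphism then descends by full faithfulness.

It remains to compute the inertia weights. Let $z$ be a $k$-point of $\tU_\infty^{\cN}$, with $k$ algebraically closed. By (a), it consists of a point $x\in\Z_p^{\cN}(k)$ and a map from the coordinate ring of $\tU_\infty$ to $\Wb_x(k)\cong k$. So there is a geometric point $y$ of $\tU_\infty$ such that $z$ is the image of a point $z_0\in k^{\cN}(k)$ under $y^{\cN}$. Consider
\[g\colon k^{\cN}\times\Gamma_y^\bullet\xrightarrow{\ \tau\ }(\Spec k\times\Gamma_y^\bullet)^{\cN}\longrightarrow Y_\bullet^{\cN}.\]

The coordinates of $z$ in $Z_\infty(k)$ are the $p$-th roots of those of $y$, because $\rho$ lies over $F$. They define the same face, so the inertia group at $z$ is $\Gamma_y$. The homomorphism $\Gamma_y\to T_\infty\to T_P$ is trivial, so the composite of $g$ with the projection to $U^{\cN}_{\log}$ factors through $k^{\cN}$. The restriction of $g$ to $z_0\times B\Gamma_y$ is therefore the inclusion of the residual gerbe at $z$.

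Write $g^*E=\bigoplus E_\lambda$. The inertia weights of $E$ at $z$ are the $\lambda$ with $z_0^*E_\lambda\ne0$. Every pair $(y,z_0)$ arises in this way. Now (2) and (3) follow from Lemma \ref{lem:point}. The proof at level $n$ is the same.
\end{proof}

\section{The classification theorem}

\subsection{The classical theory}
For a ring $R$ in which $p$ is nilpotent, let $\mathsf P(R)$ be the category of $F$-gauges $M$ over $R$ which have Tor-amplitude $[-1,0]$ and Hodge--Tate weights $0,1$, and for which $p^n\cdot\mr{id}_M\simeq0$ for some $n$. In \cite{MM} the last condition is imposed on cohomology sheaves; by their theorem the two formulations agree. A subscript $\{0,1\}$ indicates Hodge--Tate weights $0,1$.

\begin{thm}[Gardner--Madapusi, Madapusi--Mondal]\label{thm:classical}\leavevmode
\begin{enumerate}[(1)]
\item Put $\mc G(M)(C)=H^0(C^{\syn},M)$. Then $\mc G$ is an equivalence from $\mathsf P(R)$ to the category of finite locally free group schemes of $p$-power order over $R$. It commutes with base change, and $\mc G(M^\vee\{1\}[1])=\mc G(M)^*$.
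\item The same formula gives an equivalence from $\Vect_{\{0,1\}}(R^{\syn}\otimes\Z/p^n)$ to the category of $n$-truncated Barsotti--Tate groups over $R$. It commutes with base change and truncation, and $\mc G(M^\vee\{1\})=\mc G(M)^*$.
\item Let $\mc P_n$ send an animated ring to the $\infty$-groupoid of its $F$-gauges of level $n$, Tor-amplitude $[-1,0]$ and Hodge--Tate weights $0,1$. Then $\mc P_n$ is a locally finitely presented derived $p$-adic formal Artin stack. Its cotangent complex is $(\mr{gr}^{-1})^\vee\otimes\mr{gr}^0$, formed from the universal Hodge realization.
\end{enumerate}
\end{thm}

These are \cite[Thm.~A]{MM}, \cite[Thm.~A]{GM} and \cite[Thm.~4.1.1]{MM} respectively; for the last, see also \cite[Thm.~H]{GM}.

\subsection{Representability and the Hodge realization}

\begin{lem}\label{lem:hodge}
Let $k$ and $\Gamma$ be as in Lemma \ref{lem:point}. Let $M$ be a $\Gamma$-equivariant object of $\mathsf P(k)$ or of $\Vect_{\{0,1\}}(k^{\syn}\otimes\Z/p^n)$, and let $G=\mc G(M)$. Then $\Gamma$ acts trivially on $\omega_G$ and $\omega_{G^*}$ if and only if it has only the weight $0$ on the Hodge realization of $M$.
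\end{lem}

\begin{proof}
Suppose that $\Gamma$ acts trivially on $\omega_G$ and $\omega_{G^*}$. Then \eqref{eq:unip} holds for $G$. Since $\mc G$ is an additive equivalence commuting with base change, \eqref{eq:unip} holds for $M$, and hence on the cohomology of its Hodge realization. As in Lemma \ref{lem:action}, this forces all weights to vanish.

Conversely, suppose that the Hodge realization has only the weight $0$. In the first case, choose $n$ such that $p^n$ kills $M$, and put $M'=M\otimes^L\Z/p^n$. In the second case put $M'=M$. Then $N=\cO\oplus M'$ is a $\Gamma$-equivariant point of $\mc P_n(k)$. For each $k$-algebra $C$ we have natural $\Gamma(C)$-equivariant injections
\[G(C)\hookrightarrow H^0(C^{\syn}\otimes\Z/p^n,M')\hookrightarrow\pi_1(\mc P_n(C),N).\]
The first map is injective because $p^n$ kills $G(C)$. The second sends $f$ to the automorphism $\left(\begin{smallmatrix}1&0\\f&1\end{smallmatrix}\right)$ of $N_C$. Comparing $C[\varepsilon]$ with $C$ gives an equivariant injection
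\[\mr{Lie}(G)\otimes_kC\hookrightarrow\Ext^{-1}_k(N^*L_{\mc P_n},C).\]
By Theorem \ref{thm:classical}(3), the group $\Gamma(C)$ acts trivially on the target. Thus $\Gamma$ acts trivially on $\omega_G$. The same argument applies to the dual $F$-gauge, and so to $G^*$.
\end{proof}

\subsection{The equivalence}
Let $\mathsf P_{\log}(S)$ be the category of log $F$-gauges on $S$ which have Tor-amplitude $[-1,0]$ and Hodge--Tate weights $0,1$, and which are killed by a power of $p$ on each chart.

\begin{thm}\label{thm:main}
Let $S$ be an fs log scheme on which $p$ is locally nilpotent. There are canonical equivalences of categories
\begin{align*}
\mathsf P_{\log}(S)&\simeq(\fin/S)^p_{\mr d},\\
\Vect_{\{0,1\}}(S^{\syn}_{\log}\otimes\Z/p^n)&\simeq\BT_n(S),\\
\Vect_{\{0,1\}}(S^{\syn}_{\log})&\simeq\pdiv{S}.
\end{align*}
They are compatible with Cartier duality as in Theorem \ref{thm:classical}. For every chart $(U,P)$ the same equivalences hold with $U^{\syn}_{\log}$ in place of $S^{\syn}_{\log}$, functorially in $(U,P)$.
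\end{thm}

\begin{proof}
By \eqref{eq:charts} it suffices to prove the last assertion.

Step 1: Passage to the root stack. By Proposition \ref{prop:roots}, log $F$-gauges on $U^{\syn}_{\log}$ are the $F$-gauges on $U_\infty$ with unramified Hodge realization. This holds at every level, and respects Tor-amplitude and Hodge--Tate weights.

Step 2: Removal of the derived structure. Consider $F$-gauges of level $n$ which have Tor-amplitude $[-1,0]$, Hodge--Tate weights $0,1$ and unramified Hodge realization. We claim that restriction from $U_\infty$ to $U_\infty^{\cl}$ is an equivalence on these.

Such an object is a map to $\mc P_n$. By Theorem \ref{thm:classical}(3), it pulls $L_{\mc P_n}$ back to an unramified complex. So restriction is an equivalence on the underlying $\infty$-groupoids, by Lemma \ref{lem:derived}. The space $\Map(M,M')$ is a natural retract of $\mr{Aut}(M\oplus M')$, through lower triangular matrices. Hence restriction is also fully faithful, which proves the claim.

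Passing to the limit over $n$ gives the same statement for $F$-gauges without level. The conditions of being a vector bundle and of being killed by a power of $p$ are preserved and reflected. The first is tested at geometric points, and the second follows from full faithfulness.

Step 3: Passage to groups. Apply Theorem \ref{thm:classical} to the affine schemes $\tU_\infty^{\cl}\times T_\infty^j$. It identifies the equivariant objects of $\mathsf P(\tU_\infty^{\cl})$ with the finite locally free group schemes of $p$-power order on $U_\infty^{\cl}$. By Lemma \ref{lem:hodge}, having unramified Hodge realization corresponds to the condition in Proposition \ref{prop:groups}. This gives the first equivalence.

The same argument for vector bundles of level $n$ gives the second equivalence. The third is the limit of the second over $n$. Each step is functorial in the chart and commutes with duals and twists.
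\end{proof}

For vector bundles the Hodge realization is always unramified, by Lemma \ref{lem:point}. Step 3 therefore also proves the following.

\begin{cor}\label{cor:root}
For a chart $(U,P)$, the categories $\BT_n(U)$ and $\pdiv{U}$ are equivalent to the categories of all $n$-truncated Barsotti--Tate groups, respectively all $p$-divisible groups, on $U_\infty^{\cl}$.
\end{cor}

\begin{rmk}\label{rmk:formal}
Theorem \ref{thm:main} also holds for a $p$-adic fs log formal scheme $S$ with bounded $p$-power torsion, where a group on $S$ means a compatible system of groups on the $S\otimes\Z/p^m$. Indeed, the construction of $U^{\syn}_{\log}$ and Proposition \ref{prop:roots} apply unchanged to $U=\Spf A$. By \cite[Thm.~H]{GM} we have $\mc P_n(R)=\varprojlim_m\mc P_n(R\otimes^L\Z/p^m)$ for $p$-complete $R$. The systems $A\otimes^L\Z/p^m$ and $A/p^m$ are pro-isomorphic, and being unramified is a condition modulo $p$. So the $F$-gauges in the theorem also form the limit of the corresponding categories over the $S\otimes\Z/p^m$.
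\end{rmk}

\begin{rmk}\label{rmk:igusa}
In \cite[\S 2.4]{WZ1} it is left open whether an extension of an \'etale $p$-divisible group $H''$ by a classical one $H'$ admits, \'etale locally, a compatible system of monodromy operators at all levels. It need not. Let $S$ be the ordinary locus, cusps included, of a modular curve in characteristic $p$. The log $p$-divisible group of the universal log elliptic curve is such an extension, with $H'$ dual to $H''$, and it is not classical at a cusp. A compatible system on a connected \'etale neighbourhood of the cusp would give a nonzero map $H''(1)\to H'$ there. The square of the character defined by $H''$ would then be trivial on an open subgroup of $\pi_1(S)$. But this character has image $\Z_p^\times$, by Igusa's theorem \cite[Thm.~4.3]{Katz}.
\end{rmk}

\section{Moduli of truncated log Barsotti--Tate groups}

\subsection{Log apertures}
Let $\sG$ be a reductive group over $\Z_p$. Let $\mu$ be a minuscule cocharacter of $\sG$, defined over the ring of integers $\cO$ of a finite unramified extension of $\mathbb Q_p$. Let $\cY_n=\BT_n^{\sG,\mu}$ be the stack of \cite{GM}. Its points over an animated $\cO$-algebra $R$ are the $\sG$-torsors of type $\mu$ on $R^{\syn}\otimes\Z/p^n$. We use two facts about it.
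\begin{enumerate}[(i)]
\item It is a quasi-compact smooth $p$-adic formal Artin stack of dimension $0$ over $\cO$ with affine diagonal, and $\cY_{n+1}\to\cY_n$ is smooth \cite[Thm.~D]{GM}.
\item Its tangent complex is the piece $\mr{gr}^{-1}$ of the Hodge realization of the adjoint $F$-gauge. This is a vector bundle over $R\otimes^L\Z/p^n$, regarded as a complex over $R$. The statement is the case of split square-zero extensions in \cite[Thm.~G]{GM}.
\end{enumerate}

\begin{defn}
Let $(U,P)$ be a chart over $\cO$. An \textbf{$n$-truncated log $(\sG,\mu)$-aperture} on it is a $\sG$-torsor on $U^{\syn}_{\log}\otimes\Z/p^n$ whose pull-back to $\tU_\infty^{\syn}\otimes\Z/p^n$ has type $\mu$. We denote the $\infty$-groupoid of these by $\cB_n(U)$, and define $\cB_n(S)$ as the limit over the charts of $S$.
\end{defn}

For $\sG=\mr{GL}_h$, Theorem \ref{thm:main} identifies $\cB_n(S)$ with the groupoid of objects of $\BT_n(S)$ of height $h$ and of a dimension determined by $\mu$.

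\begin{prop}\label{prop:apertures}
Put $\cB_{n,r}(U)=\Map(U^{\cl}_{p^{-r}P},\cY_n)$. Then
\[\cB_n(U)=\Map(U_\infty,\cY_n)=\varinjlim_r\cB_{n,r}(U),\qquad\cB_{n,r}(U)=\Map(U_{p^{-r}P},\cY_n).\]
In particular $\cB_n(U)$ is a groupoid which does not depend on the chart, and $\cB_n$ is an \'etale stack.
\end{prop}

\begin{proof}
Choose a closed embedding $\sG\subset\mr{GL}_h$. The quotient $\mr{GL}_h/\sG$ is affine \cite[Thm.~9.4.1]{Alp}. A $\sG$-torsor is a vector bundle together with a section of the associated $\mr{GL}_h/\sG$-bundle. If $Y=\Spec C\to\cA_P$, then an affine $Y$-scheme has the same sections over $Y_\infty$ as over $Y$, because the graded ring of $Y_\infty$ has degree $0$ part $C$. Proposition \ref{prop:roots}(3) therefore extends to $\sG$-torsors. This gives the first equality.

Let $Q$ be $p^{-r}P$ or $P[1/p]$. By (ii) and Lemma \ref{lem:point}, every map $U_Q^{\cl}\to\cY_n$ pulls $L_{\cY_n}$ back to an unramified complex. By Lemma \ref{lem:derived} we may thus replace $U_Q$ by $U_Q^{\cl}$. The formula with the colimit follows from finite presentation of $\cY_n$. Finally, $U^{\cl}_{p^{-r}P}$ is the $p^r$-th root stack of the log scheme $U$, which is independent of the chart and commutes with strict base change \cite{TV}.
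\end{proof}

\subsection{Algebraicity}

\begin{thm}\label{thm:moduli}
Let $S$ be an fs log scheme over $\cO$ on which $p$ is locally nilpotent. Give every $S$-scheme the induced log structure. Then $\cB_n$ is an algebraic stack, smooth of relative dimension $0$ over $S$, and $\cB_{n+1}\to\cB_n$ is smooth.
\end{thm}

\begin{proof}
The statement is \'etale local on $S$ and stable under strict base change. So we may take $S=\Spec(\cO/p^m)[P]$. We use Artin's criterion in the form of \cite[Thm.~A]{Hall}. It says that a limit preserving \'etale stack over an excellent scheme is algebraic if it is homogeneous, formal objects over complete noetherian local rings are effective, and its automorphisms, deformations and obstructions are given by coherent functors.

Step 1: Limits and homogeneity. By Proposition \ref{prop:apertures}, $\cB_n$ is an \'etale stack. It is limit preserving because $\cY_n$ is a finitely presented $1$-stack.

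Let $A'\to A$ be surjective with nilpotent kernel, and let $B\to A$ be any map of $\cO(S)$-algebras. Then $B\times_AA'$ is a homotopy fibre product. It remains one after derived tensor product with $\Z[P[1/p]]$ over $\Z[P]$. A derived Artin stack preserves such fibre products, so the formula $\cB_n(U)=\Map(U_\infty,\cY_n)$ gives
\[\cB_n(B\times_AA')=\cB_n(B)\times_{\cB_n(A)}\cB_n(A').\]

Step 2: Deformations. Let $U=\Spec A$ and $\xi\in\cB_n(U)$. By Lemma \ref{lem:descent}, the unramified complex $\xi^*L_{\cY_n}$ is the pull-back of a perfect complex $L_\xi$ over $A$. It has Tor-amplitude $[0,1]$ and rank $0$.

A square-zero extension $A'\to A$ with ideal $J$ induces a square-zero extension of $U_\infty$ by $J\otimes^L_A\cO_{U_\infty}$. Taking parts of degree $0$ gives
\begin{equation}\label{eq:def}
R\Hom(\xi^*L_{\cY_n},J\otimes^L_A\cO_{U_\infty})=R\Hom_A(L_\xi,J).
\end{equation}
Thus automorphisms, deformations and obstructions are governed by $\Ext^i_A(L_\xi,J)$ for $i=-1,0,1$. These functors of $J$ are coherent, and the last one vanishes.

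Step 3: Effectivity. The computation \eqref{eq:def} is equally valid on $U_{p^{-r}P}$, with the same result. Hence $\cB_{n,r}\to\cB_n$ is formally \'etale.

Let $(A,\mathfrak m)$ be a complete noetherian local ring. The stack $U^{\cl}_{p^{-r}P}$ is the quotient of a finite $A$-scheme by a finite flat group scheme. Since $\cY_n$ is algebraic, formal objects of $\cY_n$ are effective over each term of the action groupoid \cite[Tag 07X8]{Sta}. Therefore
\[\cB_{n,r}(A)=\varprojlim_i\cB_{n,r}(A/\mathfrak m^i)=\Bigl(\varprojlim_i\cB_n(A/\mathfrak m^i)\Bigr)\times_{\cB_n(A/\mathfrak m)}\cB_{n,r}(A/\mathfrak m).\]
Taking the colimit over $r$ gives $\cB_n(A)=\varprojlim_i\cB_n(A/\mathfrak m^i)$.

So $\cB_n$ is algebraic. By Step 2 it is smooth of relative dimension $0$. The relative cotangent complex of $\cY_{n+1}\to\cY_n$ has Tor-amplitude $[0,1]$ and is likewise unramified. The argument of Step 2 then shows that $\cB_{n+1}\to\cB_n$ is smooth.
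\end{proof}

\begin{cor}
Let $U\subset U'$ be a strict square-zero thickening with ideal $J$ of affine fs log schemes on which $p$ is nilpotent, and suppose that $U=\Spec A$ has a chart. Every $H\in\pdiv{U}$ lifts to $U'$. If $H$ has height $h$ and dimension $d$, its liftings form a torsor under $K\otimes_AJ$, where $K$ is a projective $A$-module of rank $d(h-d)$ depending only on $H$.
\end{cor}

\begin{proof}
Let $M$ be the log $F$-gauge of $H$, and let $K$ be the piece $\mr{gr}^{-1}$ of the Hodge realization of $M^\vee\otimes M$. By (ii) and \eqref{eq:def}, the liftings of $H[p^n]$ are the null-homotopies of a point in the space attached to $(K\otimes_AJ\otimes^L\Z/p^n)[1]$. The limit of these complexes over $n$ is $(K\otimes_AJ)[1]$. The corresponding space is connected, and its only nonzero homotopy group is $\pi_1=K\otimes_AJ$.
\end{proof}

\section{Log regular bases in characteristic $p$}

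\subsection{Log Dieudonn\'e crystals}
Let $S$ be an fs log scheme over $\F_p$. By a \textbf{crystal} we mean a crystal of finite locally free modules on the big log crystalline site of $S$ over $\Z_p$. A \textbf{Dieudonn\'e crystal} is a crystal $E$ with maps $F\colon\varphi^*E\to E$ and $V\colon E\to\varphi^*E$ such that both composites are $p$. Here $\varphi^*$ is pull-back by Frobenius.

Let $(U,P)$ be a chart. A crystal on $U$ is determined by its values on strict affine objects. The stack $\cA_P$ is \'etale over the stack of log structures \cite{Ols}. So these objects can be described as affine PD thickenings $Y\subset Y'$, with $p$ nilpotent on $Y'$, together with a map $Y\to U$ and an extension of $Y\to\cA_P$ to $Y'$. We call this category $\Cris(U)$, and its category of crystals $\Crys(U)$.

We need the following consequence of prismatic Dieudonn\'e theory.

\begin{thm}[Ansch\"utz--Le Bras]\label{thm:alb}
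Let $R$ be a filtered colimit of smooth algebras over a perfect $\F_p$-algebra. The crystalline Dieudonn\'e functor of \cite{BBM} is an anti-equivalence from $p$-divisible groups over $R$ to Dieudonn\'e crystals over $R$.
\end{thm}

Indeed, $R$ is quasi-syntomic, so \cite[Thm.~4.74 and \S 4.3]{ALB} give an anti-equivalence onto the admissible Dieudonn\'e crystals. Admissibility is automatic because $R\to R_{\mr{perf}}$ is a quasi-syntomic cover by a perfect ring; see also \cite[Thm.~5.2]{Ino}.

\subsection{The crystalline equivalence}

\begin{thm}\label{thm:crys}
Let $S$ be a locally noetherian log regular scheme over $\F_p$. There is an anti-equivalence from $\pdiv{S}$ to the category of Dieudonn\'e crystals on $S$. After pull-back to $\tU_\infty$, for any chart $(U,P)$, it is the functor of \cite{BBM}.
\end{thm}

\begin{proof}
The construction below is functorial in the chart. Both sides are \'etale stacks, so we may work on a chart $(U,P)$ for which the torsor $\tU$ is trivial.

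Step 1: The root stack is ind-smooth. The completed local rings of $U$ have the form $k[[\overline M_{U,s}\oplus\mathbb N^r]]$, by \cite[Thm.~3.2]{Kat94}. Hence $U\to\cA_P\otimes\F_p$ is flat, and so is $\tU\to Z_P\otimes\F_p$. A fibre of the latter map is a base change, along a field extension of $\F_p$, of the product of a torus with a log stratum of $U$. The strata are regular and $\F_p$ is perfect, so the fibres are geometrically regular.

By Popescu's theorem \cite[Tag 07GC]{Sta}, $\cO(\tU)$ is a filtered colimit of smooth $\F_p[P]$-algebras. Consequently each $Y_j=\tU_\infty\times T_\infty^j$ is classical, and its coordinate ring is a filtered colimit of smooth algebras over a perfect ring.

Put $\Crys(U_\infty)=\varprojlim_j\Crys(Y_j)$, where the $Y_j$ carry no log structure. By Corollary \ref{cor:root} and Theorem \ref{thm:alb}, $\pdiv{U}$ is anti-equivalent to the category of Dieudonn\'e crystals in $\Crys(U_\infty)$.

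Step 2: The pull-back functor. We may view $\Crys(U_\infty)$ as the crystals on the category $\Cris(U_\infty)$ of affine PD thickenings $Y\subset Y'$ with a map $Y\to U_\infty$. The kernel of $\cO(Y')/p\to\cO(Y)$ is killed by Frobenius. So any map $Y\to Z_M$, with $M$ uniquely $p$-divisible, extends uniquely to $Y'$. Thus $Y\to\cA_\infty$ extends uniquely to $Y'$. This gives a functor $\Cris(U_\infty)\to\Cris(U)$, and hence a pull-back
\[\pi^*\colon\Crys(U)\longrightarrow\Crys(U_\infty)\]
which commutes with $\varphi^*$.

Step 3: Descent of crystals. Choose a closed immersion of $U$ into $X=Z_P\times\mathbb A^I$ over $\cA_P$, with $I$ possibly infinite. Let $X^j$ be the $(j+1)$-fold fibre product of $X$ over $\cA_P$. Let $D^j$ be the PD envelope of $U$ in $X^j$, compatible with the divided powers of $p$, and put $D^j_m=D^j\otimes\Z/p^m$. Every object of $\Cris(U)$ maps to some $D^0_m$, and the $D^j$ are the self-products of $D^0$. So
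\[\Crys(U)=\varprojlim_{m,j}\Vect(D^j_m).\]

Let $R=\cO(\widetilde X^j)$, which is flat over $\Z[P]$. Let $J\subset R$ be the ideal of $\tU$, and put $R_\infty=R\otimes_{\Z[P]}\Z[P[1/p]]$. By Step 1 we have $\mr{Tor}_1^R(R/J,R_\infty)=0$, so $J\otimes_RR_\infty=JR_\infty$. Under this condition PD envelopes commute with base change \cite[Prop.~3.21]{BO}. Hence the PD envelope of $\tU_\infty$ in $\widetilde X^j_\infty$ is $(\widetilde D^j)_\infty^{\cl}$.

For an object of $\Cris(U_\infty)$, a map to $D^j$ in $\Cris(U)$ is therefore the same as a map of PD thickenings to $(D^j)_\infty^{\cl}$. So these stacks form the \v Cech nerve of a cover of the final object, and
\[\Crys(U_\infty)=\varprojlim_{m,j}\Vect\bigl((D^j_m)_\infty^{\cl}\bigr).\]
Each $D^j_m$ has the same geometric points as $U$. By Lemma \ref{lem:descent}, the functor $\pi^*$ is fully faithful, and a crystal lies in its essential image if and only if its value on $U_\infty$ is unramified.

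Step 4: Dieudonn\'e crystals are unramified. Let $E$ be a Dieudonn\'e crystal on $U_\infty$, and let $y\colon\Spec k\to\tU_\infty$ be a geometric point. Pull $E$ back to $\Spec k\times\Gamma_y^\bullet$ and evaluate it on the thickenings $\Spec W_m(k)\times\Gamma_y^\bullet$. In the limit we obtain a finite free $W(k)$-module $\bigoplus_\lambda E_\lambda$ graded by $\Lambda_y$. Its reduction modulo $p$ is the fibre of $E$ at $y$.

The Frobenius of $\Spec k\times\Gamma_y^\bullet$ lifts to the product of the Witt vector Frobenius with $\varphi$. So $F$ maps $E_\lambda$ semilinearly to $E_{p\lambda}$, and it is bijective on the direct sum after inverting $p$. The finite set $\Sigma=\{\lambda:E_\lambda\neq0\}$ thus satisfies $\Sigma=p\Sigma$, which forces $\Sigma\subset\{0\}$.

By Step 3 the crystal $E$ descends to $U$. The maps $F$ and $V$ descend by full faithfulness. Together with Step 1, this proves the theorem.
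\end{proof}

\appendix

\section{The Teichm\"uller map of a perfect monoid}

\begin{lem}\label{lem:teich}
If $M$ is a uniquely $p$-divisible commutative monoid, then $\tau\colon Z_M\times\Z_p^{\cN}\to Z_M^{\cN}$ is an isomorphism.
\end{lem}

\begin{proof}
For a derived $p$-complete animated ring $B$, let $B^\flat$ be the inverse limit of $\pi_0(B)/p$ along Frobenius. The ring $\Z[M]$ is flat over $\Z$ and perfect modulo $p$, so its $p$-completed cotangent complex vanishes. Hence $\Map(\Z[M],B)$ is the set $\Hom(M,B^\flat)$. It suffices to show that the map $C^\flat\to\Wb_x(C)^\flat$ induced by $\tau$ is bijective for all $x\in\Z_p^{\cN}(C)$.

Let $I$ and $\rho$ be as in \S\ref{ss:syn}(a). Let $\mathfrak a\subset\pi_0C$ be the ideal generated by $p$ and the image of $I$. It is nilpotent, say $\mathfrak a^e=0$. Put $\overline C=\pi_0(C)/\mathfrak a$, so that $\overline C{}^\flat=C^\flat$. The composite
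\[C^\flat\longrightarrow\Wb_x(C)^\flat\xrightarrow{\ \rho\ }\overline C{}^\flat=C^\flat\]
is Frobenius, which is bijective. So it is enough to prove that the second map is injective.

Let $b=(b_i)_{i\geq0}$ lie in its kernel. The functor $\Wb_x(-)^\flat=\Map(\Z[t^{1/p^\infty}],\Wb_x(-))$ is an fpqc sheaf, and countably many faithfully flat $C$-algebras are dominated by a single one. We may therefore assume that each $b_i$ is the image of some $w_i=[c_i]+V(w_i')\in W(\pi_0C)$.

The zeroth coordinate of $F(w_i)$ lies in $\mathfrak a$. So $c_i^p\in\mathfrak a$, and $c_i^{pe}=0$. Since $V(w_i')^2=pV(w_i'^{\,2})$, we get $w_i^{pe+1}\equiv0$ modulo $p$. Thus $b_i^{pe+1}=0$ for all $i$. Choosing $m$ with $p^m>pe$ gives $b_i=b_{i+m}^{p^m}=0$.
\end{proof}

\section{Derived and classical root stacks}

\begin{lem}\label{lem:derived}
Let $A$ be a discrete ring in which $p$ is nilpotent, let $U=\Spec A\to\cA_P$ be a map, and let $Q$ be $\frac1mP$ or $P[1/p]$. Let $\cY$ be a locally finitely presented derived $p$-adic formal Artin stack, and let $\xi\colon U_Q^{\cl}\to\cY$ be such that $\xi^*L_{\cY}$ is unramified. Then the space of extensions of $\xi$ to $U_Q$ is contractible.
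\end{lem}

\begin{proof}
Let $B$ be the graded animated ring of $\tU_Q$, and put $U_i=[\Spec\tau_{\leq i}B/T_Q]$. Derived Artin stacks are nilcomplete and $T_Q$ is flat, so $\Map(U_Q,\cY)=\varprojlim_i\Map(U_i,\cY)$.

For $i\geq1$, the stack $U_i$ is a square-zero extension of $U_{i-1}$ by $\pi_i(B)[i]$. The extensions to $U_i$ of a map $U_{i-1}\to\cY$ lying over $\xi$ are therefore the null-homotopies of a graded map $\xi^*L_{\cY}\to\pi_i(B)[i+1]$.

By Lemma \ref{lem:descent}, $\xi^*L_{\cY}$ is the pull-back of a perfect complex $L$ over $A$. Hence
\[R\Hom_{U_Q^{\cl}}(\xi^*L_{\cY},\pi_iB)=R\Hom_A(L,(\pi_iB)_0).\]
This vanishes, because $(\pi_iB)_0=\pi_i(A)=0$. So every stage of the tower has contractible fibres over $\xi$, and so does its limit.
\end{proof}

\end{document}
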